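\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pp}{\mathcal{P}}

\title[Lattices in products of trees]{On the Hopf property for lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Examples of Wise and of Burger and Mozes show that a cocompact lattice in a product of trees need
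not be residually finite. We prove that every such lattice is nevertheless Hopfian, and that this
remains true when rank-one symmetric spaces are allowed among the factors. When no factor is
two-ended and the lattice has no nontrivial finite normal subgroup, we show that every endomorphism
whose image has finite index is an automorphism. We deduce that every finitely generated group
quasi-isometric to a direct product of nonabelian free groups and cocompact rank-one lattices is
Hopfian.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{Hopfian} if each of its surjective endomorphisms is injective. Mal'cev showed that
finitely generated residually finite groups are Hopfian, and this accounts for all cocompact
lattices in semisimple Lie groups. Hyperbolic groups are also Hopfian, by theorems of Sela
\cite{Sela} and of Weidmann and Reinfeldt \cite{WR}. Nonpositive curvature is not enough: Wise
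\cite{Wise96} found a non-Hopfian CAT(0) group, and Leary and Minasyan \cite{LM} found one which acts
geometrically on the product of a tree and a Euclidean plane.

Cocompact lattices in products of trees lie between these classes. They include products of free
groups, many arithmetic groups, and the fundamental groups of compact complete square complexes.
They need not be residually finite \cite{Wise07}, they can be simple \cite{BM}, and irreducible ones
can form infinite ascending chains \cite{CV}.

Some of these lattices are residually finite, and others have no infinite proper quotients, by the
normal subgroup theorems of \cite{BS, BM}. In both cases the Hopf property is immediate. But many
lattices are of neither kind, and whether they must be Hopfian appears to have been unknown even for
two trees. Nor is the usual route through equations available: hyperbolic groups are equationally
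Noetherian \cite{WR}, whereas lattices in products of trees need not be
(Example~\ref{eg:equations}).

In Section~\ref{sec:main} we prove that every cocompact lattice in a finite product of trees and
rank-one symmetric spaces is Hopfian. We assume nothing about irreducibility, torsion or local
actions. In the absence of two-ended factors and finite normal subgroups we obtain the stronger
cofinite Hopf property, which Bridson, Groves, Hillman and Martin \cite{BGHM} studied for relatively
hyperbolic groups and for lattices in Lie groups. After a reduction in Section~\ref{sec:reduced}, the
superrigidity theorem of Monod and Shalom \cite{MS} extends an endomorphism of the lattice to the
ambient product. This leaves two difficulties, because the factors can have many normal subgroups.
First, the extension might kill some factors and map another across several. We exclude this by
passing to a lattice with fewer factors. Second, the extension might have a kernel inside one factor.
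We exclude this by comparing the covolume of the original lattice with the covolumes of auxiliary
lattices in the individual trees. In Section~\ref{sec:qi} we apply our results to quasi-isometry
classes of direct products, and explain why cyclic factors cannot be allowed freely there.

\section{Background}

By a \emph{factor} we mean a locally finite simplicial tree or a rank-one symmetric space of
noncompact type. If $X$ is a tree, then $\Isom(X)$ denotes its group of simplicial automorphisms. We
subdivide when necessary so that our groups act on trees without inversions. An action is
\emph{geometric} if it is isometric, proper and cocompact.

We write $\Pp_n$ for the class of groups $\Gamma$ for which there are factors $X_1, \dots, X_k$ with
$k \le n$ and a homomorphism $\Gamma \to \prod_i \Isom(X_i)$ such that the resulting action on
$\prod_i X_i$ is geometric. So $\Pp_0$ consists of the finite groups. The class $\Pp_n$ is closed
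under passing to subgroups of finite index. Its members are finitely generated, and since a product
of factors is CAT(0), each member has a bound on the orders of its finite subgroups.

All our locally compact groups are second countable, and all our lattices are cocompact. A group
which contains a lattice is unimodular. We use the following two theorems. The first is part of the
Existence Theorem of \cite{BK}, and the second is proved in \cite{MS} (see also \cite{MMS}).

\begin{theorem}[Bass--Kulkarni]\label{thm:BK}
Let $X$ be a locally finite tree, and let $G$ be a closed unimodular subgroup of $\Isom(X)$ which
acts cocompactly. Then $G$ contains a lattice which is a free group.
\end{theorem}

\begin{theorem}[Monod--Shalom]\label{thm:MS}
Let $n \ge 2$, and let $\Gamma$ be a lattice in a product $G_1 \times \dots \times G_n$ of locally
compact groups which projects densely to each $G_i$. Let $X$ be a factor on which $\Isom(X)$ acts
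cocompactly, and let $\pi : \Gamma \to \Isom(X)$ be a homomorphism. Suppose that
$L := \overline{\pi(\Gamma)}$ is not amenable and has no nontrivial compact normal subgroup. Then
there exist $i$ and a continuous homomorphism $\alpha : G_i \to L$ such that
$\pi = \alpha \circ \pr_i$.
\end{theorem}

An endomorphism of a group is \emph{cofinite} if its image has finite index. Let $G$ be a unimodular
group with Haar measure $\mu$. A continuous cofinite endomorphism $\alpha$ of $G$ with closed image
is an open map, by the open mapping theorem, and so its powers are also open and cofinite. We call
$\alpha$ a \emph{covering} if, in addition, its kernel is discrete. A covering is a local
isomorphism, so there is a constant $c(\alpha) > 0$ such that $\mu(\alpha(E)) = c(\alpha)\mu(E)$ for
every Borel set $E$ on which $\alpha$ is injective. We define
\[
    \delta(\alpha) := c(\alpha)\,[G : \alpha(G)].
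\]
Powers of a covering are coverings, and $c(\alpha^m) = c(\alpha)^m$. A direct product of coverings is
a covering, and $\delta(\alpha_1 \times \alpha_2) = \delta(\alpha_1)\delta(\alpha_2)$.

Suppose that $\alpha$ is a covering and that $\Lambda$ is a lattice of $G$ contained in $\alpha(G)$.
Then $\alpha^{-1}(\Lambda)$ is discrete, and $\alpha$ induces a homeomorphism of
$G/\alpha^{-1}(\Lambda)$ onto $\alpha(G)/\Lambda$ which multiplies measure by $c(\alpha)$. So
$\alpha^{-1}(\Lambda)$ is a lattice, and with both covolumes computed in $G$ we have
\begin{equation}\label{eq:covol}
    \covol(\alpha^{-1}(\Lambda)) = \covol(\Lambda)/\delta(\alpha).
\end{equation}

\section{Standard groups and reduced lattices}\label{sec:reduced}

In this section we remove the bounded and two-ended factors. The arguments are routine, and we
include them because the induction in Section~\ref{sec:main} produces trees over which we have no
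control.

\begin{defn}
Let $X$ be a rank-one symmetric space, or a locally finite tree with no leaves and more than two
ends. A subgroup of $\Isom(X)$ is \emph{standard} if it is closed and unimodular and acts cocompactly
on $X$. A \emph{reduced lattice with $n$ factors} is a lattice in a product
$G_1 \times \dots \times G_n$ of standard groups which projects densely to each $G_i$.
\end{defn}

Observe that closed finite-index subgroups of standard groups are standard, and that for $X$ as
above, $\Isom(X)$ acts faithfully on the boundary $\partial X$.

\begin{lemma}\label{lem:standard}
Let $G \le \Isom(X)$ be standard.
\begin{enumerate}
\item The group $G$ has no finite orbit in $\partial X$. If $X$ is a symmetric space, then either
$G$ is discrete or $G$ contains the identity component of $\Isom(X)$.
\item Let $H$ be a subgroup of $G$ whose closure has finite index, and let $M$ be a nontrivial
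subgroup of $\Isom(X)$ normalised by $H$. Then $M$ contains a discrete free subgroup of rank two, and
the centraliser of $M$ in $\Isom(X)$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first statement of~(1), it suffices to show that a standard group fixes no point of
$\partial X$. If $X$ is a symmetric space, then $G$ has finite covolume in $\Isom(X)$, and the Borel
density theorem implies that $G$ fixes no boundary point and that its Lie algebra is an ideal. This
proves~(1) in that case.

Suppose that $X$ is a tree and that $G$ fixes an end $\xi$. Let $b : G \to \ZZ$ be the Busemann
character at $\xi$. Cocompactness implies that $b \ne 0$, so some $g \in G$ translates along an axis
towards $\xi$. Fix a vertex $v$ on this axis. The open subgroups $G_v \le G_{gv} \le \cdots$ have
equal measure because $G$ is unimodular, so they are equal. Their union is $\ker b$. Hence $G$ is
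compact-by-cyclic and $X$ is two-ended, which is a contradiction.

For~(2), note that $H$ has limit set $\partial X$ and, by~(1), no finite orbit there. So $H$ acts
minimally on $\partial X$. Both the limit set of $M$ and the set of boundary points fixed by $M$ are
closed and $H$-invariant. Since $M \ne 1$, it follows that $M$ fixes no boundary point. If $M$ had
bounded orbits, then it would fix a point $x \in X$, hence all of $Hx$, and hence all of $\partial X$.
So the limit set of $M$ is $\partial X$. Thus $M$ is non-elementary: it contains a Schottky subgroup,
and the attracting points of its hyperbolic elements are dense in $\partial X$. An isometry which
centralises $M$ fixes all of these points, so it is trivial.
\end{proof}

\begin{rmk}\label{rmk:radical}
Applying Lemma~\ref{lem:standard}(2) in each coordinate shows that a finite-index subgroup of a
reduced lattice has no nontrivial amenable normal subgroup.
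\end{rmk}

\begin{lemma}\label{lem:reduce}
Each $\Gamma \in \Pp_n$ has a finitely generated virtually abelian normal subgroup $A$ such that
$\Gamma/A$ is trivial or isomorphic to a reduced lattice with at most $n$ factors. If none of the
factors on which $\Gamma$ acts is two-ended, then $A$ is finite.
\end{lemma}
\begin{proof}
Replace each tree by a minimal invariant subtree, and discard those which become points. The action
is still geometric, and the remaining trees have no leaves. Let $G_i$ be the closure of the image of
$\Gamma$ in $\Isom(X_i)$. The homomorphism $\Gamma \to \prod_i G_i$ has finite kernel, and its image
$\Gamma'$ is a lattice. So each $G_i$ is unimodular, and is standard unless $X_i$ is a line. Write
$\prod_i G_i = S \times E$, where $S$ is the product of the standard factors. Then $E$ is a finitely
generated virtually abelian discrete group, and is trivial if there are no lines.

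Since $S$ is open, $\Delta := \Gamma' \cap S$ is a lattice in $S$. It is finitely generated and is
normalised by $\pr_S(\Gamma')$. By Lemma~\ref{lem:standard}(2), its centraliser in $S$ is trivial.
An element of the normaliser of $\Delta$ which is close enough to the identity commutes with a finite
generating set for $\Delta$, so this normaliser is discrete. Hence $\pr_S(\Gamma')$ is a lattice in
$S$, and it projects densely to each factor. We take $A$ to be the kernel of $\Gamma \to S$. This is
an extension of a finite group by a subgroup of $E$, so it has the required properties.
\end{proof}

\section{Endomorphisms of lattices}\label{sec:main}

In this section we prove our two main theorems. They are stated for finite extensions of groups in
$\Pp_n$, so they also cover lattices which permute the factors.

\begin{theorem}\label{thm:hopf}
Let $\Gamma$ be a group with a finite-index subgroup in $\Pp_n$. Then every cofinite endomorphism of
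$\Gamma$ has finite kernel, and $\Gamma$ is Hopfian.
\end{theorem}

The groups $\ZZ$ and $\ZZ/2\ZZ$ have cofinite endomorphisms which are not automorphisms. The second
theorem says that two-ended factors and finite normal subgroups are the only sources of such
endomorphisms.

\begin{theorem}\label{thm:cofinite}
Let $\Gamma$ be a group with a finite-index subgroup in $\Pp_n$, and suppose that none of the factors
on which this subgroup acts is two-ended. If $\Gamma$ has no nontrivial finite normal subgroup, then
every cofinite endomorphism of $\Gamma$ is an automorphism.
\end{theorem}

The main technical ingredient concerns a single factor. It bounds the numbers $\delta(\alpha^m)$
above, and shows that suitable further bounds force $\alpha$ to be injective. The lattice in the
product will later supply those further bounds.

\begin{prop}\label{prp:factor}
Let $G \le \Isom(X)$ be standard, and let $\alpha$ be a continuous cofinite endomorphism of $G$ with
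closed image. Then
\begin{enumerate}
\item $\alpha$ is a covering;
\item $\sup_m \delta(\alpha^m) < \infty$; and
\item if $\inf_m \delta(\alpha^m) > 0$ and $\sup_m [G : \alpha^m(G)] < \infty$, then $\alpha$ is
injective.
\end{enumerate}
\end{prop}
\begin{proof}
Write $N_m := \ker \alpha^m$. We first show that if $X$ is a symmetric space, then $\alpha$ is an
automorphism which preserves Haar measure. All three statements then follow. By
Lemma~\ref{lem:standard}(1) there are two cases, and both are classical.

Suppose that $G$ contains the identity component $S$ of $\Isom(X)$. Since $S$ is simple and has
finite index, and since $\alpha$ has infinite image, $N_1 \cap S = 1$. So $N_1$ is finite, and is
trivial by Lemma~\ref{lem:standard}(2). Since $\alpha$ is open, $\alpha(S) = S$. So $\alpha$ induces
an injection of the finite group $G/S$, and is an automorphism. It preserves the Killing form, and
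hence Haar measure.

Suppose that $G$ is discrete. Then $G$ is a finitely generated subgroup of some
$\mathrm{GL}_d(\RR)$. The sets $R_m$ of homomorphisms $G \to \mathrm{GL}_d(\RR)$ which kill $N_m$
form a decreasing sequence of algebraic sets, so $R_m = R_{m+1}$ for some $m$. Since
$\alpha^m \in R_m$, we have $N_{m+1} = N_m$. That is, $\alpha$ is injective on the finite-index
subgroup $\alpha^m(G)$. So again $N_1$ is finite, and hence trivial. Isomorphic lattices in
$\Isom(X)$ have equal covolume, by Mostow rigidity or the Gauss--Bonnet formula. Hence
$\alpha(G) = G$.

For the rest of the proof we suppose that $X$ is a tree. Our first claim adapts the valency argument
used to prove chain conditions for normal subgroups in \cite{CM, RW}.

\begin{claim}\label{claim:V}
There is a compact open subgroup $V$ of $G$ such that $V \cap N_m = 1$ for all $m$.
\end{claim}

For a vertex $w$, let $P_m(w)$ be the permutation group induced by $N_m \cap G_w$ on the neighbours
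of $w$. These finite groups increase with $m$. Since the $N_m$ are normal and $G$ has finitely many
orbits of vertices, there exists $l$ such that $P_m(w) = P_l(w)$ for all $m \ge l$ and all $w$. Let
$K$ be the kernel of the action of $G$ on the set of $N_l$-orbits of vertices, and fix a vertex $v$.
Then $K \subseteq N_l G_v$. So $\alpha^l(K)$ lies in the compact open subgroup $V := \alpha^l(G_v)$,
and it is normalised by $\alpha^l(G)$. Lemma~\ref{lem:standard}(2) forces $\alpha^l(K) = 1$, so
$K = N_l$.

Fix $m \ge l$ and $g \in N_m \cap G_v$. We show that $gw \in N_l w$ for every vertex $w$, by
induction on the distance from $v$ to $w$. Suppose that $gw = hw$ with $h \in N_l$. Then
$h^{-1}g \in N_m \cap G_w$, so some $h' \in N_l \cap G_w$ agrees with $h^{-1}g$ on the neighbours of
$w$. Hence $gw' = hh'w' \in N_l w'$ for each neighbour $w'$ of $w$, completing the induction. Thus
$N_m \cap G_v \subseteq K = N_l$ for every $m$. Now if $g \in G_v$ and $\alpha^l(g) \in N_m$, then
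$g \in N_{m+l} \cap G_v \subseteq N_l$, so $\alpha^l(g) = 1$. This proves Claim~\ref{claim:V}, and
hence also~(1).

We call a lattice in $G$ \emph{thin} if it meets every conjugate of $V$ trivially.

\begin{claim}\label{claim:thin}
There is a constant $C$ such that every free quotient of a thin lattice $\Theta$ has rank at most
$C \covol(\Theta)$. Thin lattices of a given covolume fall into finitely many isomorphism classes.
\end{claim}

Since there are finitely many orbits of vertices, there exists $B$ such that each $G_w$ meets some
conjugate of $V$ in a subgroup of index at most $B$ in $G_w$. So the vertex stabilisers of a thin
lattice $\Theta$ have order at most $B$. For each vertex $v$, we have
\[
    \covol(\Theta) = \sum_{w \in \Theta \backslash Gv} \frac{\mu(G_v)}{|\Theta_w|}
        \ge \frac{\mu(G_v)}{B}\,|\Theta \backslash Gv|.
\]
Since $X$ has bounded valency, it follows that there is a constant $C$, independent of $\Theta$, such
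that $\Theta \backslash X$ has at most $C\covol(\Theta)$ edges. So $\Theta$ is the fundamental group
of a graph of groups with at most $C\covol(\Theta)$ edges, in which all the groups have order at most
$B$. This gives the second assertion. A homomorphism from $\Theta$ to a free group kills the vertex
groups, so it factors through the fundamental group of the graph $\Theta \backslash X$. This gives
the first assertion, and proves Claim~\ref{claim:thin}.

By Theorem~\ref{thm:BK}, there is a free lattice $\Lambda$ in $G$. It has rank at least two because
$X$ has more than two ends. Each $\Lambda_m := \Lambda \cap \alpha^m(G)$ has finite index in
$\Lambda$, so $\alpha^{-m}(\Lambda_m)$ is a lattice. To see that it is thin, suppose that
$g \in \alpha^{-m}(\Lambda_m)$ lies in a conjugate of $V$. Then $\alpha^m(g)$ lies in a compact
subgroup and in the torsion-free discrete group $\Lambda$. So $g \in N_m$, and Claim~\ref{claim:V}
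gives $g = 1$.

Let $\kappa := (\rank \Lambda - 1)/\covol(\Lambda) > 0$. Since $\Lambda_m$ is a free quotient of
$\alpha^{-m}(\Lambda_m)$, the Schreier formula, Claim~\ref{claim:thin} and~\eqref{eq:covol} give
\[
    \kappa \covol(\Lambda_m) \le \rank \Lambda_m \le C \covol(\alpha^{-m}(\Lambda_m))
        = C\,\frac{\covol(\Lambda_m)}{\delta(\alpha^m)}.
\]
Hence $\delta(\alpha^m) \le C/\kappa$ for all $m$, which is~(2).

Finally, suppose that the hypotheses of~(3) hold. Then the sequence
$c(\alpha)^m = \delta(\alpha^m)/[G : \alpha^m(G)]$ is bounded away from both $0$ and $\infty$, so
$c(\alpha) = 1$. The decreasing sequence $\alpha^m(G)$ is eventually equal to an open subgroup $G'$
of finite index, and $\alpha$ restricts to a surjective covering $\beta$ of $G'$ with
$\delta(\beta) = 1$. The lattices $\Theta_m := \beta^{-m}(\Lambda \cap G')$ are thin, because
$\Theta_m \le \alpha^{-m}(\Lambda_m)$, and by~\eqref{eq:covol} they all have the same covolume. So
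Claim~\ref{claim:thin} gives $m < m'$ such that $\Theta_m \cong \Theta_{m'}$. Finitely generated
virtually free groups are residually finite and hence Hopfian, so the surjection
$\beta^{m'-m} : \Theta_{m'} \to \Theta_m$ is injective. Its kernel contains $\ker\beta = N_1 \cap G'$.
Thus $N_1$ is finite, and Lemma~\ref{lem:standard}(2) implies that $N_1 = 1$.
\end{proof}

We now turn to products.

\begin{lemma}\label{lem:extend}
Let $\Gamma \le G = G_1 \times \dots \times G_n$ be a reduced lattice, and let $\phi$ be a cofinite
endomorphism of $\Gamma$. Then there exist a function $\sigma$ from $\{1, \dots, n\}$ to itself and
continuous homomorphisms $\alpha_i : G_{\sigma(i)} \to G_i$ with infinite image such that
\begin{equation}\label{eq:Phi}
    \Phi(g_1, \dots, g_n) := \big(\alpha_1(g_{\sigma(1)}), \dots, \alpha_n(g_{\sigma(n)})\big)
\end{equation}
extends $\phi$.
\end{lemma}
\begin{proof}
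If $n = 1$, then $\Gamma$ is both discrete and dense in $G$, so $\Gamma = G$ and we take
$\alpha_1 = \phi$. Suppose that $n \ge 2$. For each $i$, the closure of $\pr_i(\phi(\Gamma))$ has
finite index in $G_i$. By Lemma~\ref{lem:standard}(2), it is not amenable and has no nontrivial
compact normal subgroup. So we can apply Theorem~\ref{thm:MS} to $\pr_i \circ \phi$.
\end{proof}

A homomorphism between two different lattices can certainly spread one factor over several: every
lattice is a quotient of a free group. The next lemma shows, inductively, that a cofinite
endomorphism cannot.

\begin{lemma}\label{lem:permutation}
Suppose that every cofinite endomorphism of every group in $\Pp_{n-1}$ has finite kernel. Then the
function $\sigma$ of Lemma~\ref{lem:extend} is a permutation.
\end{lemma}
\begin{proof}
Let $J$ be the image of $\sigma$, and suppose that $|J| < n$. For $j \in J$, let
$N_j := \bigcap_{\sigma(i) = j} \ker \alpha_i$. Then~\eqref{eq:Phi} gives
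\[
    \ker \Phi = \prod_{j \in J} N_j \times \prod_{j \notin J} G_j.
\]

For each $j \in J$ we define a closed normal subgroup $M_j$ of $G_j$ which is open in $N_j$, and a
factor $Y_j$ on which $G_j/M_j$ acts continuously, properly and cocompactly. Let $X_j$ be the factor
on which $G_j$ acts. If $X_j$ is a symmetric space, then $N_j$ has infinite index in $G_j$, so it is
discrete by Lemma~\ref{lem:standard}(1). In this case we take $M_j := 1$ and $Y_j := X_j$. If $X_j$
is a tree, let $M_j$ be the subgroup generated by the vertex stabilisers in $N_j$, and let
$Y_j := M_j \backslash X_j$. Then $M_j$ is normal in $G_j$, and is open in $N_j$ and hence closed.
Since $M_j$ is generated by elements which fix vertices, $Y_j$ is a tree. It is locally finite, and
$G_j/M_j$ acts on it cocompactly. The vertex stabilisers for this action are the images of those of
$G_j$, so they are compact and open.

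Let $H := \prod_{j \in J} G_j/M_j$, and let $q : G \to H$ be the quotient map. Then
$\Phi = \Psi \circ q$ for a continuous homomorphism $\Psi : H \to G$, whose kernel
$\prod_{j \in J} N_j/M_j$ is discrete. Since $\Gamma$ is discrete, so is $\Psi^{-1}(\Gamma)$. This
group contains $\Delta := q(\Gamma)$, which is cocompact in $H$ because $q$ is surjective. So
$\Delta$ is a lattice in $H$. It therefore acts geometrically on $\prod_{j \in J} Y_j$, and belongs
to $\Pp_{n-1}$.

The map $q \circ \Psi$ restricts to an endomorphism $\psi$ of $\Delta$ with image
$q(\phi(\Gamma))$. So $\psi$ is cofinite, and $\ker \psi$ is finite by hypothesis. Since
$\Psi(\Delta) = \phi(\Gamma)$, we have $\phi(\Gamma) \cap \ker q = \Psi(\ker \psi)$. This group is
finite, and $\phi(\Gamma)$ has finite index in $\Gamma$, so $\Gamma \cap \ker q$ is finite.

Now fix $k \notin J$, and a compact set $F$ such that $G = F\Gamma$. Since $G_k$ is not compact, the
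set $\Gamma \cap F^{-1}G_k$ is infinite. But $q$ kills $G_k$, so it carries this set into the finite
set $\Delta \cap q(F^{-1})$. This contradicts the finiteness of $\Gamma \cap \ker q$.
\end{proof}

\begin{prop}\label{prp:induction}
For every $n \ge 0$,
\begin{enumerate}
\item each cofinite endomorphism of a reduced lattice with at most $n$ factors is an automorphism;
and
\item each cofinite endomorphism of a group in $\Pp_n$ has finite kernel.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on $n$, the case $n = 0$ being clear. Suppose that both statements hold for
$n - 1$.

For~(1), let $\phi$ be a cofinite endomorphism of a reduced lattice
$\Gamma \le G = G_1 \times \dots \times G_n$. It is enough to show that some power of $\phi$ is an
automorphism. So by Lemmas \ref{lem:extend}~and~\ref{lem:permutation} we may assume that $\phi$
extends to $\Phi = \alpha_1 \times \dots \times \alpha_n$, where each $\alpha_i$ is a continuous
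endomorphism of $G_i$.

Write $G = F\Gamma$ with $F$ compact. Then $\prod_i \alpha_i(G_i) = \Phi(F)\phi(\Gamma)$ is the
product of a compact set and a discrete subgroup, so it is closed. Hence each $\alpha_i(G_i)$ is
closed, and the same argument applies to each $\alpha_i^m(G_i)$. Since $\pr_i(\Gamma)$ is dense in
$G_i$ and $\alpha_i^m(G_i)$ contains $\pr_i(\phi^m(\Gamma))$, we deduce that
\begin{equation}\label{eq:index}
    [G_i : \alpha_i^m(G_i)] \le [\Gamma : \phi^m(\Gamma)] < \infty \quad\text{for all $i$ and $m$.}
\end{equation}
So Proposition~\ref{prp:factor} applies to each $\alpha_i$, and in particular $\Phi$ is a covering.
The lattice $\Phi^{-m}(\phi^m(\Gamma))$ contains $\Gamma$, so~\eqref{eq:covol} gives
\[
    \covol(\Gamma) \ge \frac{\covol(\phi^m(\Gamma))}{\delta(\Phi^m)}
        = \frac{[\Gamma : \phi^m(\Gamma)]\covol(\Gamma)}{\delta(\Phi^m)}.
\]
That is,
\begin{equation}\label{eq:volume}
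    1 \le [\Gamma : \phi^m(\Gamma)] \le \prod_{i=1}^n \delta(\alpha_i^m) \quad\text{for all $m$.}
\end{equation}
By Proposition~\ref{prp:factor}(2), each term of the product is bounded above independently of $m$.
So~\eqref{eq:volume} shows that each term is also bounded away from zero, and that the indices
$[\Gamma : \phi^m(\Gamma)]$ are bounded. Now~\eqref{eq:index} and Proposition~\ref{prp:factor}(3)
imply that each $\alpha_i$ is injective. Hence $\phi$ is injective, and
$[\Gamma : \phi^m(\Gamma)] = [\Gamma : \phi(\Gamma)]^m$. Since this sequence is bounded, $\phi$ is
surjective.

For~(2), let $\phi$ be a cofinite endomorphism of $\Gamma \in \Pp_n$, and let $A$ be as in
Lemma~\ref{lem:reduce}. The image of $\phi(A)$ in $\Gamma/A$ is an amenable normal subgroup of a
finite-index subgroup, so $\phi(A) \subseteq A$ by Remark~\ref{rmk:radical}. The induced endomorphism
of $\Gamma/A$ is cofinite, so it is injective by~(1). Hence $\phi^{-1}(A) = A$. It follows that
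$\ker \phi \subseteq A$, and that $\phi(A) = A \cap \phi(\Gamma)$ has finite index in $A$. So $A$ and
$A/\ker\phi$ have the same Hirsch length, and $\ker \phi$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
Suppose that $\Gamma$ has a subgroup of index $r$ in $\Pp_n$, and let $\Gamma_0$ be the intersection
of all subgroups of index at most $r$. Since $\Gamma$ is finitely generated, $\Gamma_0$ has finite
index, so it belongs to $\Pp_n$. It is normal, and is mapped into itself by every endomorphism of
$\Gamma$. A cofinite endomorphism $\phi$ of $\Gamma$ restricts to a cofinite endomorphism of
$\Gamma_0$, so Proposition~\ref{prp:induction}(2) implies that $\Gamma_0 \cap \ker\phi$ is finite.
Hence $\ker \phi$ is finite.

If $\phi$ is surjective, then $|\ker \phi^m| = |\ker \phi|^m$ for all $m$. The finite subgroups of
$\Gamma$ have bounded order, so $\ker \phi$ is trivial.
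\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cofinite}]
Let $\phi$ be a cofinite endomorphism. Its kernel is finite by Theorem~\ref{thm:hopf}, and hence is
trivial. Let $\Gamma_0$ be as in the preceding proof, and let $A \le \Gamma_0$ be as in
Lemma~\ref{lem:reduce}. Then $A$ is finite. By Remark~\ref{rmk:radical} it is the largest amenable
normal subgroup of $\Gamma_0$, so it is normal in $\Gamma$, and is therefore trivial.
Proposition~\ref{prp:induction}(1) now gives $\phi(\Gamma_0) = \Gamma_0$. Since $\phi$ is injective,
it induces an injection of the finite group $\Gamma/\Gamma_0$ into itself. So $\phi$ is surjective.
\end{proof}

\begin{example}\label{eg:equations}
A group is \emph{equationally Noetherian} if every system of equations over it in finitely many
variables is equivalent to a finite subsystem. Finitely generated groups with this property are
Hopfian. We use a construction of the kind found in \cite{Wise07} to show that groups in $\Pp_2$ need
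not have it.

Let $\Gamma_0$ be an irreducible lattice in a product $X_1 \times X_2$ of regular trees, such as one
of those in \cite{BM}. Let $H$ be the stabiliser in $\Gamma_0$ of a vertex of $X_1$. Irreducibility
means that $H$ has infinite image in $\Isom(X_1)$. Let
\[
    \Gamma := \langle \Gamma_0, t \mid th = ht \text{ for all } h \in H \rangle.
\]
Adding a loop with edge group $H$ to the graph of groups $\Gamma_0 \backslash X_1$ gives a cocompact
action of $\Gamma$ on a locally finite tree $X_1'$. The retraction onto $\Gamma_0$ which kills $t$
gives an action on $X_2$. The stabilisers of vertices of $X_1'$ act geometrically on $X_2$, so
$\Gamma \in \Pp_2$.

Consider the equations $[x, \gamma t \gamma^{-1}] = 1$ indexed by $\gamma \in \Gamma_0$. By Britton's
lemma, the solutions in $\Gamma_0$ of the equation indexed by $\gamma$ form the subgroup
$\gamma H \gamma^{-1}$. So each finite subsystem is satisfied by a finite-index subgroup of $H$. An
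element of $H$ which satisfies the whole system fixes a $\Gamma_0$-orbit in $X_1$ pointwise, and
hence acts trivially on $X_1$. Such elements form a subgroup of infinite index in $H$. So $\Gamma$ is
not equationally Noetherian, although it is Hopfian by Theorem~\ref{thm:hopf}.
\end{example}

\section{Groups quasi-isometric to direct products}\label{sec:qi}

Known rigidity theorems turn our results into statements about whole quasi-isometry classes. We need
three of them. First, if a finitely generated group is quasi-isometric to a product
$H_1 \times \dots \times H_n$ of non-elementary hyperbolic groups, then it has a finite-index
subgroup which acts geometrically, and factor by factor, on a product of proper spaces $Y_i$
quasi-isometric to the $H_i$ \cite[Section~6.1]{Margolis}. Second, a cobounded quasi-action on a
regular tree of finite valency at least three is quasi-conjugate to an isometric action on a tree of
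bounded valency \cite[Theorem~1]{MSW}. Third, a cobounded quasi-action on a rank-one symmetric space
is quasi-conjugate to an isometric action on that space. This last result combines the work of
several authors, and is stated in this form in \cite[Theorem~4.4]{SW}.

\begin{cor}\label{cor:qi}
Suppose that each of $H_1, \dots, H_n$ is either a nonabelian free group of finite rank or a
cocompact lattice in the isometry group of a rank-one symmetric space of noncompact type. Let
$\Gamma$ be a finitely generated group quasi-isometric to $H_1 \times \dots \times H_n$. Then
$\Gamma$ is Hopfian. If $\Gamma$ has no nontrivial finite normal subgroup, then every cofinite
endomorphism of $\Gamma$ is an automorphism.
\end{cor}
\begin{proof}
A finite-index subgroup $\Gamma_0$ acts geometrically on a product $\prod_i Y_i$ as above. Its action
on each $Y_i$ is cobounded, so it is quasi-conjugate to an action on a factor $X_i$ which is
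quasi-isometric to $H_i$. In particular, $X_i$ is not two-ended. Quasi-conjugacy preserves
coboundedness and metric properness, so $\Gamma_0$ acts geometrically on $\prod_i X_i$. The result
now follows from Theorems \ref{thm:hopf}~and~\ref{thm:cofinite}.
\end{proof}

\begin{example}
The corollary fails if two of the $H_i$ are allowed to be infinite cyclic. Let $\Gamma$ be the HNN
extension of the additive group $\ZZ[i]$ whose stable letter $t$ conjugates $(2-i)z$ to $(2+i)z$ for
each $z \in \ZZ[i]$. Leary and Minasyan \cite{LM} show that $\Gamma$ acts geometrically on the product
of a $10$-regular tree and a Euclidean plane, and that it is not Hopfian. Indeed, the endomorphism
which fixes $t$ and multiplies $\ZZ[i]$ by $5$ is surjective, because its image contains the coprime
ideals $(2+i)^2\ZZ[i]$ and $(2-i)^2\ZZ[i]$. Writing $a$ for $1 \in \ZZ[i]$, it kills the commutator
$[tat^{-1}, a]$, which is nontrivial by Britton's lemma. This does not contradict
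Theorem~\ref{thm:hopf}: the element $t$ acts on the plane as a rotation of infinite order, so no
finite-index subgroup of $\Gamma$ preserves a splitting of the plane into two lines.
\end{example}

\begin{rmk}
We do not know whether Corollary~\ref{cor:qi} holds for arbitrary non-elementary hyperbolic groups
$H_i$. Our argument relies on two properties of trees which are not available for hyperbolic graphs
in general. One is Theorem~\ref{thm:BK}. The other, used in Lemma~\ref{lem:permutation}, is that the
quotient of a tree by a group generated by vertex stabilisers is again a tree.
\end{rmk}

\end{document}
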